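\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^{n-1}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cS}{\mathcal S}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\tN}{\widetilde N}
\newcommand{\step}[1]{\medskip\noindent\textit{#1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dist}{dist}

\title[Translators of Gauss curvature flows]{Translating solitons for sub-affine-critical Gauss curvature flows in all dimensions}
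\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We classify the convex translating solitons of the $K^\alpha$-flow in $\R^{n+1}$, for all $n\ge2$ and $0<\alpha<1/(n+2)$, in terms of shrinking solitons in $\R^n$. Every translator is an entire graph whose rescaled level sets converge to a unique shrinker. The translators with a given limit are parametrized by finitely many Jacobi fields and by the convergent trajectories of a finite-dimensional ODE. For an integrable shrinker the Jacobi fields alone suffice.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the convex hypersurfaces that move by translation when they are evolved by a power of their Gauss curvature $K$. Let $n\ge2$ and $\alpha>0$. A \emph{translator} is a smooth hypersurface which bounds a closed convex subset of $\R^{n+1}$ and whose outer unit normal $\mathbf n$ satisfies $K^\alpha=-\mathbf n\cdot e_{n+1}>0$. It is the graph of a convex function $u$ on an open convex set $\Omega\subset\R^n$, with $u\to\infty$ at $\partial\Omega$ and
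\begin{equation}\label{translator}
\det D^2u=(1+|Du|^2)^{-a/2},\qquad a=\frac1\alpha-n-2.
\end{equation}
The Legendre transform $v$ of $u$ solves
\begin{equation}\label{dual}
\det D^2v=f(y):=(1+|y|^2)^{a/2}\qquad\text{in }\Omega^*=Du(\Omega).
\end{equation}
Thus $Du$ is a monotone map transporting Lebesgue measure to $f\,dy$.

At the affine-critical power $\alpha=1/(n+2)$, the entire translators are paraboloids by the theorem of J\"orgens~\cite{J}, Calabi~\cite{Ca} and Pogorelov~\cite{P}. Urbas~\cite{U} described the translators for $\alpha>1/2$, where they are graphs over bounded domains. For $0<\alpha<1/2$, Jian--Wang~\cite{JW} constructed infinitely many entire translators without rotational symmetry. Above the critical power, closed convex solutions of the flow become round, as Brendle--Choi--Daskalopoulos~\cite{BCD} proved in general. Below it they can degenerate, see Andrews~\cite{A00}, and translators are the expected models of the resulting Type~II singularities.

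The closest earlier work is that of Choi--Choi--Kim~\cite{CCK}, who settled the sub-affine-critical range for surfaces, that is, $n=2$ and $\alpha<1/4$. They found the growth rate of a translator, proved that its level sets converge to one of the shrinking curves listed by Andrews~\cite{A03}, and classified the translators by means of Jacobi fields. Their growth estimate rests on the planar theory of Daskalopoulos--Savin~\cite{DS} for the equation $\det D^2v=|y|^a$. For $n\ge3$ we know of no earlier result giving the growth rate of a general translator, the shape of its large level sets, or a classification. We address all three questions.

From now on $0<\alpha<1/(n+2)$, so that $a>0$. Put
\[
m=n+a,\qquad b=\frac mn>1,\qquad \beta=1+b>2,\qquad
\sigma=\frac b\beta=\frac{1-2\alpha}{1+(n-2)\alpha}.
\]
For a function $s$ on $\Sp$ write $A[s]=\nabla^2s+sI$. A \emph{shrinker} is a smooth positive function $H$ on $\Sp$ with $A[H]>0$ and
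\begin{equation}\label{shrinker}
b\,H^{m+1}\det A[H]=1.
\end{equation}
It is the support function of a convex body in $\R^n$ that shrinks homothetically under the $K^{\alpha/(1-\alpha)}$-flow. Equation \eqref{shrinker} is also the isotropic $L_p$ Minkowski problem with $p=-m<-n$. Extend $H$ to be homogeneous of degree one, let $H^\circ$ be the gauge of the body, and set
\[
w=\frac1\beta H^\beta,\qquad w^*=\sigma\,(H^\circ)^{1/\sigma}.
\]
These two functions are Legendre transforms of each other.

\begin{theorem}\label{asymptotic}
Every translator is an entire graph, and $\Omega^*=\R^n$. There is a unique shrinker $H$ such that
\[
u(x)=(1+o(1))\,w^*(x),\qquad v(y)=(1+o(1))\,w(y)\qquad\text{at infinity}.
\]
The hypersurfaces $(\ell/\sigma)^{-\sigma}\{u=\ell\}$ converge smoothly, as $\ell\to\infty$, to the hypersurface with support function $H$.
\end{theorem}

Fix a shrinker $H$, and let $\cM_H$ be the set of entire convex solutions of \eqref{dual} with $v/w\to1$. We call $v\in\cM_H$ \emph{fast} if $v-w=O(|y|^{\beta-\gamma})$ for some $\gamma>0$. The linearized problem involves Hilbert's operator and a quadratic polynomial,
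\[
\cL\varphi=\tr\bigl(A[H]^{-1}A[H\varphi]\bigr)-(n-1)\varphi,\qquad
\Lambda(\mu)=\frac{\mu(\mu-1)}b+(n-1)\mu.
\]
The operator $-\cL$ is self-adjoint and nonnegative on $L^2(\Sp,H^{-m}d\omega)$. The polynomial $\Lambda$ increases on $[0,\infty)$, and $\Lambda(\beta)=n+m$. Define
\[
\cJ_H=\operatorname{span}\bigl\{H(y)^\mu\varphi(y/|y|):0\le\mu<\beta,\ -\cL\varphi=\Lambda(\mu)\varphi\bigr\},
\qquad Z_H=\ker(\cL+n+m).
\]
The dimension of $\cJ_H$ is the number of eigenvalues of $-\cL$ below $n+m$. Let $\Pi$ be the orthogonal projection onto $Z_H$. We say that $H$ is \emph{integrable} if it lies on a manifold of shrinkers of dimension $\dim Z_H$. This is the case when $Z_H$ is trivial or comes only from rotations.

\begin{theorem}\label{classification}
Let $H$ be any shrinker. There is a Lipschitz vector field $X$ on $Z_H$, with $X(0)=0$, for which the following holds. Let $\cS_H$ be the set of $z\in Z_H$ whose trajectory $z(\tau)$ under $X$ tends to $0$ as $\tau\to\infty$. There is a bijection
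\[
\cS_H\times\cJ_H\longrightarrow\cM_H,\qquad(z,\xi)\longmapsto v_{z,\xi},
\]
continuous in $\xi$ for locally uniform convergence, with these properties.
\begin{enumerate}
\item[(i)] On the level set $\{H=e^\tau\}$, regarded as a copy of $\Sp$,
\[
\Pi\bigl(H^{-\beta}(v_{z,\xi}-w)\bigr)=z(\tau)+O(e^{-\delta\tau})
\]
for some $\delta>0$. The solution $v_{z,\xi}$ is fast if and only if $z=0$.
\item[(ii)] If $v_1\ne v_2$ are fast, then $v_2-v_1=\phi+o(|y|^\mu)$ for a nonzero $\phi\in\cJ_H$ which is homogeneous of some degree $\mu$. For each fast $v_1$, every such $\phi$ occurs.
\item[(iii)] If $H$ is integrable, then $\cS_H=\{0\}$.
\end{enumerate}
\end{theorem}

In particular every shrinker is the limit of some translator. For the round shrinker, $\cL$ is the Laplacian of $\Sp$. Hence $Z_H=\{0\}$ unless $n+m=j(j+n-2)$ for an integer $j$, and $\cJ_H$ is built from the spherical harmonics of the degrees $j$ with $j(j+n-2)<n+m$. The last theorem gives a fully explicit answer near the critical power. It also shows that the factor $\cS_H$ cannot be dropped when $n\ge3$.

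\begin{theorem}\label{round}
\textup{(i)} There is $\alpha_*(n)<1/(n+2)$ such that the following holds for $\alpha_*<\alpha<1/(n+2)$. Let $v_0$ be a radial solution of \eqref{dual}, and let $\mu>0$ solve $\Lambda(\mu)=2n$. For each traceless symmetric matrix $\Xi$ there is a translator, unique up to translation, with
\[
v(y)=v_0(y)+|y|^{\mu-2}\,y\cdot\Xi y+o(|y|^\mu).
\]
There are no other translators.

\textup{(ii)} Let $n\ge3$, and let $n+m=j(j+n-2)$ with $j\ge4$ even. Let $H$ be round, and let $\varphi$ be a nonzero zonal harmonic of degree $j$. There are a translator and a constant $c\ne0$ with
\[
v(y)=w(y)\Bigl(1+\frac{c\,\varphi(y/|y|)+o(1)}{\log|y|}\Bigr).
\]
\end{theorem}

\begin{remark}
Theorems~\ref{asymptotic} and~\ref{classification} reduce the classification to compact and finite-dimensional data. We do not list the shrinkers, except for $\alpha$ near $1/(n+2)$, and we do not compute $\cS_H$ for a general non-integrable $H$. The range $1/(n+2)<\alpha\le1/2$ is not treated.
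\end{remark}

The main tool comes from optimal transport. Collins--Tong~\cite[Theorem~3.1]{CT} found a monotonicity formula for the mass of the sets $\{x\cdot Du<h\}$, allowing homogeneous densities, and used it to study the shape of small sections. Chen--Li--Li--Liu--Wu~\cite[Section~4]{CLLLW}, building on Chen--Li--Wang~\cite{CLiW}, wrote it as a radial energy identity and used blow-ups with vanishing energy to control sections for non-convex polyhedral targets. We run their scheme with $h\to\infty$. Proposition~\ref{monotonicity} is that identity with a Gaussian weight, and we do not claim it as new. The new observation is that for $a>0$ the monotone quantity dominates the eccentricity of the sections and decreases as they grow. Large sections are therefore round in every dimension, and this replaces the planar theory of~\cite{DS}.

The remaining steps adapt known methods. Uniqueness of the limit follows Simon~\cite{S}, with a functional of the kind used by Andrews~\cite{A97}. Integrability and logarithmic convergence play the same roles as in Allard--Almgren~\cite{AA} and Adams--Simon~\cite{AS}. The field $X$ comes from a centre manifold in the sense of Kirchg\"assner~\cite{K}, and we pass from exterior to entire solutions by barriers, as in Caffarelli--Li~\cite{CL}.

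Section~\ref{preliminaries} collects notation and estimates for sections. Section~\ref{radial} proves the growth bound and the homogeneity of blow-downs. Theorems~\ref{asymptotic}, \ref{classification} and~\ref{round} are proved in Sections~\ref{uniqueness}, \ref{moduli} and~\ref{ball}. Appendix~\ref{appendix} supplies the \L ojasiewicz inequality.

\section{Preliminaries}\label{preliminaries}

\subsection{Notations}
The volume of $E\subset\R^n$ is $|E|$, and $E^\circ$ is its polar set. Dilations are centred at the origin. We put $\omega=y/|y|$. The letters $c,C$ stand for positive constants, and $\approx$ means that a ratio lies between two such constants.

A convex function on an open convex set is of \emph{Legendre type} if it is differentiable and strictly convex and its gradient tends to infinity at each boundary point. Its conjugate is then of Legendre type on the interior of its own domain, and the two gradients are mutually inverse homeomorphisms \cite[Theorem~26.5]{R}. The function $u$ of a translator is of this type.

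Besides the existence, comparison and stability theorems for Alexandrov solutions, we use two facts due to Caffarelli and Pogorelov; see \cite{C90} and \cite[Chapters~2--4]{F}.
\begin{enumerate}
\item[(M1)] Suppose $c\le\det D^2\phi\le C$ in an open convex set. If the contact set of $\phi$ with a supporting plane has more than one point, then it has no extreme point in that open set.
\item[(M2)] A strictly convex solution with smooth positive right-hand side is smooth. If convex solutions converge locally uniformly to a strictly convex function, and their right-hand sides converge locally smoothly to a positive function, then the solutions converge locally smoothly.
\end{enumerate}

\subsection{Basic estimates}
Along the graph $y=Du(x)$ we write
\[
\Psi=x\cdot y=u(x)+v(y),
\]
and we regard $\Psi$ as a function of either variable. The next lemma is a form of Caffarelli's doubling argument.

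\begin{lemma}\label{sections}
Let $u$ on $\Omega$ and $v$ on $\Omega^*$ be conjugate functions of Legendre type, with $u,v\ge0$ and $u(0)=v(0)=0$ at interior points. Suppose that $|Dv(E)|=\int_Eq^{a/2}\,dy$ for Borel sets $E\subset\Omega^*$, where $q\ge0$ is a polynomial of degree at most two. Put $S_h=\{u<h\}$ and $S_h^*=\{v<h\}$. For all $h>0$,
\begin{gather}
|S_h|\approx|\{x:\Psi<h\}|\approx|S_h^*|\sup_{S_h^*}q^{a/2},\qquad
|S_h|\,|S_h^*|\approx h^n,\label{volumes}\\
-S_h\subset CS_h,\qquad -S_h^*\subset CS_h^*.\label{balance}
\end{gather}
The constants depend only on $n$ and an upper bound for $a$.
\end{lemma}

\begin{proof}
Both sections are bounded, since the origin is interior to both domains. If $V'\subset V$ are convex bodies with $|V'|\ge c|V|$, then
\begin{equation}\label{doubling}
\int_{V'}q^{a/2}\,dy\approx|V|\sup_Vq^{a/2}.
\end{equation}
To see this, normalize $V$ by John's lemma. Then $V'$ contains a ball of fixed radius, and the polynomials $q$ with $\sup_Vq=1$ form a compact set.

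We have $u(x)\le\Psi(x)\le u(2x)$, so $\frac12S_h\subset\{\Psi<h\}\subset S_h$. The same inclusions hold in the $y$ variable. As $dx=q^{a/2}dy$, \eqref{doubling} gives the first part of \eqref{volumes}.

Next,
\begin{equation}\label{polar}
h\operatorname{int}S_h^\circ\subset S_h^*\subset2hS_h^\circ.
\end{equation}
The second inclusion follows from $x\cdot y\le u(x)+v(y)$. For the first, let $x\cdot y\le\theta h$ on $S_h$, with $\theta<1$. Convexity gives $x\cdot y\le\theta u(x)$ on $\Omega\setminus S_h$, so $v(y)\le\theta h$.

Choose an ellipsoid $E$ centred at $0$ and a point $y_1$ with $y_1+E\subset\overline{S_h^*}\subset y_1+nE$. Since $0\le v<h$ on $S_h^*$, the map $Dv$ sends $y_1+\frac12E$ into $2hE^\circ$. By \eqref{doubling} and the first part of \eqref{volumes},
\[
|S_h|\le C|Dv(y_1+\tfrac12E)|\le Ch^n/|S_h^*|.
\]
Together with \eqref{polar} this gives $|S_h||S_h^\circ|\le C$. After a linear map, $S_h$ contains a unit ball and lies in $B_{2n}$. Its polar then contains $B_{1/(2n)}$ and a vector of length $1/d$, where $d=\dist(0,\partial S_h)\le2n$. Hence $c/d\le|S_h||S_h^\circ|\le C$. So $d\ge c$ and $|S_h||S_h^\circ|\approx1$. In view of \eqref{polar}, the remaining assertions follow.
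\end{proof}

\begin{corollary}\label{entire}
If $v$ is a smooth solution of \eqref{dual} of Legendre type, then $\Omega=\Omega^*=\R^n$.
\end{corollary}

\begin{proof}
Any point of the graph of $Du$ can be moved to the origin, and this only translates $q=1+|y|^2$. Taking $h$ large in \eqref{balance}, we get $x_0-(x_1-x_0)/C\in\Omega$ for all $x_0,x_1\in\Omega$. If $\Omega$ had a supporting hyperplane, we could fix $x_1$ and let $x_0$ approach it, which is absurd. The same reasoning applies to $\Omega^*$.
\end{proof}

Translators thus correspond exactly to entire smooth convex solutions of \eqref{dual}. Translating the hypersurface adds an affine function to $v$. We next compute the operator and its linearization on homogeneous functions.

\begin{lemma}\label{homogeneous}
Let $H>0$ be smooth with $A[H]>0$, and let $w=H^\beta/\beta$. For $y\ne0$, $\mu\in\R$ and $\varphi=\varphi(\omega)$,
\begin{gather}
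\det D^2w=b|y|^a\bigl(H^{m+1}\det A[H]\bigr)(\omega),\label{detw}\\
w^{ij}D_{ij}(H^\mu\varphi)=H^{\mu-\beta}\bigl(\Lambda(\mu)+\cL\bigr)\varphi,\label{linear}
\end{gather}
where $(w^{ij})=(D^2w)^{-1}$.
\end{lemma}

\begin{proof}
By homogeneity, take $|y|=1$. Project an orthonormal basis of $y^\perp$ along $y$ onto $\ker DH(y)$, obtaining $e_1,\dots,e_{n-1}$. The basis $(y,e_1,\dots,e_{n-1})$ has determinant $\pm1$. In it, $D^2w$ is block diagonal with blocks $bH^\beta$ and $H^{\beta-1}A[H]$. This gives \eqref{detw}. The corresponding diagonal blocks of the Hessian of $H^\mu\varphi=H^{\mu-1}(H\varphi)$ are
\[
\mu(\mu-1)H^\mu\varphi\qquad\text{and}\qquad
H^{\mu-1}\bigl(A[H\varphi]+(\mu-1)\varphi A[H]\bigr).
\]
Taking the trace against $(D^2w)^{-1}$ gives \eqref{linear}.
\end{proof}

The cofactor matrix of $A[H]$ is divergence free, so
\[
(H\det A[H])\,\cL\varphi=\operatorname{div}\bigl(H^2\cof A[H]\,\nabla\varphi\bigr).
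\]
For a shrinker, $H\det A[H]=H^{-m}/b$. This gives the self-adjointness and the sign of $\cL$ stated in the introduction.

\section{A monotonicity formula at infinity}\label{radial}

Throughout this section and the next, we translate so that $v(0)=0$ and $Dv(0)=0$. For $\lambda\ge1$ set
\[
v_\lambda(y)=\lambda^{-\beta}v(\lambda y),\qquad\text{so that}\qquad
\det D^2v_\lambda=(\lambda^{-2}+|y|^2)^{a/2}.
\]

\begin{theorem}\label{blowdown}
We have $v(y)\approx|y|^\beta$ for $|y|\ge1$. Every sequence $\lambda_j\to\infty$ has a subsequence along which $v_{\lambda_j}$ converges to $H^\beta/\beta$ for some shrinker $H$. The convergence is locally uniform in $\R^n$ and locally smooth in $\R^n\setminus\{0\}$.
\end{theorem}

\subsection{Monotonicity}
Put $\kappa=m/\beta=n\sigma$ and $G=D^2v(y)$, and define
\[
M(h)=\int_{\R^n}e^{-\Psi/h}\,dx,\qquad F(h)=h^{-\kappa}M(h),\qquad
Q=\bigl|G^{1/2}y-b\,G^{-1/2}x\bigr|^2.
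\]

\begin{proposition}\label{monotonicity}
For all $h>0$,
\begin{equation}\label{identity}
-\beta^2h^{\kappa+2}F'(h)\ge\int_{\R^n}Q\,e^{-\Psi/h}\,dx.
\end{equation}
\end{proposition}

\begin{proof}
The function $\Psi$ grows at least linearly in each variable. Also
\[
x\cdot D_x\Psi=\Psi+x\cdot G^{-1}x\ge0,\qquad y\cdot D_y\Psi=\Psi+y\cdot Gy\ge0.
\]
We may therefore integrate by parts along each ray. In the $x$ variable this gives
\[
nM=\frac1h\int(\Psi+x\cdot G^{-1}x)\,e^{-\Psi/h}\,dx.
\]
In the $y$ variable we use $dx=f\,dy$ and $\operatorname{div}(yf)\le mf$ to get
\[
mM\ge\frac1h\int(\Psi+y\cdot Gy)\,e^{-\Psi/h}\,dx.
\]
Multiply the first relation by $b^2$ and add the second. Since $b^2n+m=m\beta$ and $y\cdot Gy+b^2x\cdot G^{-1}x=Q+2b\Psi$, we obtain
\[
m\beta M\ge\frac1h\int(\beta^2\Psi+Q)\,e^{-\Psi/h}\,dx
=\beta^2hM'+\frac1h\int Q\,e^{-\Psi/h}\,dx.
\]
As $m\beta=\beta^2\kappa$, this is \eqref{identity}.
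\end{proof}

\subsection{Growth and blow-down limits}

\begin{proof}[Proof of Theorem~\ref{blowdown}]
\step{Step 1. Large sections are round.}
Let $h\ge1$ and $R_h=\sup_{S_h^*}|y|$. By \eqref{volumes} and the monotonicity of $F$,
\[
|S_h|\le CM(h)\le CF(1)h^\kappa.
\]
The two parts of \eqref{volumes} now give
\[
|S_h^*|\ge ch^{n-\kappa}=ch^{n/\beta},\qquad
R_h^a\le C\,\frac{|S_h|}{|S_h^*|}\le Ch^{(m-n)/\beta}=Ch^{a/\beta}.
\]
Here we use $a>0$ to conclude that $R_h\le Ch^{1/\beta}$. So $h^{-1/\beta}S_h^*$ is a convex set of bounded diameter whose volume is bounded below. It contains a ball of fixed radius, and by \eqref{balance} it contains such a ball centred at $0$. This proves $v\approx|y|^\beta$ for $|y|\ge1$.

\step{Step 2. Compactness.}
Along a subsequence, $v_{\lambda_j}\to w$ locally uniformly, where $w\approx|y|^\beta$ and $\det D^2w=|y|^a$ in the Alexandrov sense. The contact sets of $w$ are compact. One with more than one point would have an extreme point different from $0$, contrary to (M1). Hence $w$ is strictly convex. By (M2), the convergence is smooth away from $0$.

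\step{Step 3. Homogeneity.}
Divide \eqref{identity} by $h^{\kappa+2}$ and integrate over $h\ge1$. Keeping only $h\in[\Psi,2\Psi]$ at each point, we find
\[
\int_{\{\Psi\ge1\}}Q\,\Psi^{-\kappa-1}f\,dy\le CF(1)<\infty.
\]
Since $\kappa\beta=m$, the integral of this expression for $v_\lambda$ over a compact set $E\subset\R^n\setminus\{0\}$ equals the integral for $v$ over $\lambda E$. It therefore tends to zero, and $D^2w\,y=b\,Dw$ for $y\ne0$. Thus $y\cdot Dw-\beta w$ is constant. The constant is zero, because $0\le y\cdot Dw(y)\le w(2y)\to0$ as $y\to0$.

Hence $w=H^\beta/\beta$, with $H$ positive, smooth and homogeneous of degree one. From $D^2w>0$ we get $A[H]>0$, and \eqref{detw} gives \eqref{shrinker}.
\end{proof}

\section{Uniqueness of the blow-down}\label{uniqueness}

\begin{theorem}\label{unique}
The shrinker $H$ in Theorem~\ref{blowdown} does not depend on the sequence. If $H$ is integrable, then $v$ is fast.
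\end{theorem}

Shrinkers are critical points of the functional
\[
J(s)=\frac1n\int_{\Sp}s\det A[s]+\frac1{bm}\int_{\Sp}s^{-m},
\]
whose $L^2$ gradient is $\cG(s)=\det A[s]-s^{-m-1}/b$. In this section $\|\cdot\|$ is the norm of $L^2(\Sp)$.

\begin{proof}
\step{Step 1. The equation for the level sets.}
Let $\rho(\omega,\ell)$ be the support function of $\{u\le\ell\}$. The boundary point with normal $\omega$ is $x=\rho\omega+\nabla\rho$, and there $y=Du(x)=\omega/\rho_\ell$. Hence
\[
dx=\rho_\ell\det A[\rho]\,d\omega\,d\ell,\qquad
dy=-\rho_{\ell\ell}\,\rho_\ell^{-n-1}\,d\omega\,d\ell.
\]
Put $\ell=\sigma e^{t/\sigma}$, $\rho=e^ts(\omega,t)$ and $P=s+s_t$. Then $\rho_\ell=e^{-t/b}P$, and the relation $dx=f\,dy$ becomes
\begin{equation}\label{level}
\det A[s]=\Bigl(\frac Pb-P_t\Bigr)P^{-m-2}\bigl(1+e^{-2t/b}P^2\bigr)^{a/2}.
\end{equation}

By Theorem~\ref{blowdown}, the Legendre transforms of $v_{\lambda_j}$ converge smoothly to $w^*$ away from $0$. So every sequence $t_j\to\infty$ has a subsequence along which $s(\omega,t_j+t)$ converges locally smoothly to a shrinker $H(\omega)$. It follows that for large $t$ all derivatives of $s$ are bounded, that $s\ge c$ and $A[s]\ge cI$, and that $s_t,s_{tt}\to0$ uniformly. Expanding \eqref{level}, with $k=1+(m+1)/b$, we get
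\begin{equation}\label{damped}
\cG(s)=-s^{-m-2}(s_{tt}+ks_t)+O\bigl(s_t^2+|s_ts_{tt}|+e^{-2t/b}\bigr).
\end{equation}

\step{Step 2. Energy decay.}
Let $\cE(t)=J(s)+\frac12\int s^{-m-2}s_t^2$. By \eqref{damped}, for large $t$,
\[
\cE'(t)\le-c\|s_t\|^2+Ce^{-4t/b}.
\]
As $\cE\ge0$, it has a limit $\cE_\infty$. Define
\[
T(t)=\int_t^\infty\bigl(\|s_t(\cdot,r)\|^2+e^{-4r/b}\bigr)\,dr,\qquad
d(t)^2=T(t-1)-T(t+1).
\]
Then $T(t)\le C(\cE(t)-\cE_\infty)+Ce^{-4t/b}$. Differentiating \eqref{level} in $t$ shows that $s_t$ solves a uniformly elliptic linear equation in $(\omega,t)$. Its coefficients are bounded in every $C^l$, and its right-hand side is $O(e^{-2t/b})$ in every $C^l$. Interior estimates and \eqref{damped} give
\begin{equation}\label{interior}
\sup_{\Sp}\bigl(|s_t|+|s_{tt}|+|\cG(s)|\bigr)+e^{-2t/b}\le Cd(t).
\end{equation}

\step{Step 3. Finite length.}
The limits of $s(\cdot,t)$ form a compact set of shrinkers in $C^{2,1/2}(\Sp)$, on which $J=\cE_\infty$. Cover this set by finitely many of the neighbourhoods in Lemma~\ref{lojasiewicz}. We obtain $\theta\in(0,\frac12]$ such that $|J(s)-\cE_\infty|^{1-\theta}\le C\|\cG(s)\|$ for large $t$. By \eqref{interior},
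\[
T(t+1)\le T(t)\le Cd(t)^{1/(1-\theta)}.
\]
For $T_j=T(2j)$ and large $j$ this says
\begin{equation}\label{recursion}
T_{j+1}^{2(1-\theta)}\le C(T_j-T_{j+1}).
\end{equation}
We claim that $(T_j-T_{j+1})^{1/2}\le C(T_j^\theta-T_{j+1}^\theta)$. If $T_{j+1}\le T_j/2$, the left side is at most $T_j^\theta$ and the claim is clear. Otherwise \eqref{recursion} bounds the left side by $CT_j^{\theta-1}(T_j-T_{j+1})$, and the claim follows from the concavity of $r^\theta$. Summing over $j$ gives $\int^\infty\|s_t\|\,dt<\infty$. So $s(\cdot,t)$ converges to a single shrinker $H$.

\step{Step 4. The integrable case.}
If $H$ is integrable, Lemma~\ref{lojasiewicz} allows $\theta=\frac12$. Then $T_j$ decays geometrically by \eqref{recursion}, and \eqref{interior} gives $s-H=O(e^{-\gamma t})$ for some $\gamma>0$. This means $u=w^*(1+O(|x|^{-\gamma}))$. For large $y$, the suprema defining $v(y)$ and $w(y)$ are attained where $|x|\approx|y|^b$. Hence $v-w=O(|y|^{\beta-b\gamma})$.
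\end{proof}

\begin{proof}[Proof of Theorem~\ref{asymptotic}]
Combine Corollary~\ref{entire} with Theorems~\ref{blowdown} and~\ref{unique}. The normalization at the origin changes $v$ by an affine function, which does not affect the conclusions.
\end{proof}

\section{Classification of translators}\label{moduli}

We fix a shrinker $H$. We first show that a solution near infinity determines an entire solution, and then we parametrize the solutions near infinity. Note that $m-\beta=b(n-1)-1>0$.

\subsection{From exterior to entire solutions}

\begin{lemma}\label{gluing}
Let $\hat v$ be a smooth solution of \eqref{dual} outside a compact set, with $D^j(\hat v-w)=o(|y|^{\beta-j})$ for $j\le2$. There is a unique $v\in\cM_H$ with $v-\hat v\to0$ at infinity. Moreover $v-\hat v=O(|y|^{-\gamma})$ for every $0<\gamma<m-\beta$.
\end{lemma}

\begin{proof}
Uniqueness follows from the comparison principle. A regularized maximum of $w$ and $1+|y|^2$ is a smooth function with positive Hessian that equals $w$ outside a compact set. Add to it $\hat v-w$, cut off between radii $R$ and $2R$ so that it vanishes in $B_R$. For large $R$ we obtain a smooth function on $\R^n$ with positive Hessian which agrees with $\hat v$ near infinity. We call it $\hat v$ again.

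At infinity, $\varkappa:=\hat v^{ij}\hat v_i\hat v_j/\hat v$ tends to $w^{ij}w_iw_j/w=1/\sigma$. Put $k=1+\gamma/\beta$, so that $1<k<n\sigma$. Choose $r_0>\max\{0,\min\hat v\}$ so that $\det D^2\hat v=f$ and $k\varkappa<n$ on $\{\hat v\ge r_0\}$. For an increasing function $\Phi(r)$ with $\Theta=(\Phi')^n$, we have on this set
\[
\det D^2\bigl(\Phi(\hat v)\bigr)=f\cdot\Bigl(\Theta+\frac\varkappa n\,r\Theta'\Bigr)\Big|_{r=\hat v}.
\]
Define
\begin{gather*}
\Theta_-(r)=1+C_0\max\{r,r_0\}^{-k},\qquad
\Theta_+(r)=1-\bigl(r_0/\max\{r,r_0\}\bigr)^k,\\
\Phi_\pm(r)=r+\int_r^\infty\bigl(1-\Theta_\pm^{1/n}\bigr).
\end{gather*}
Then $\Phi_-(r)\le r\le\Phi_+(r)$ and $\Phi_\pm(r)=r+O(r^{1-k})$.

The function $\Phi_-(\hat v)$ is locally $C^{1,1}$. Its Hessian determinant is at least $f$ on $\{\hat v>r_0\}$, and also on $\{\hat v<r_0\}$ if $C_0$ is large. Its Hessian is a rank-one perturbation of a positive matrix, so it is positive. Thus $\Phi_-(\hat v)$ is a convex subsolution. The function $\Phi_+(\hat v)$ is convex and $C^1$. It is constant on $\{\hat v\le r_0\}$ and has Hessian determinant at most $f$ elsewhere. Thus it is an Alexandrov supersolution.

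Solve \eqref{dual} in $\{\hat v<r\}$ with boundary value $r$. The solution lies between $\Phi_-(\hat v)$ and $\Phi_+(\hat v)$. A subsequential limit as $r\to\infty$ is an entire solution $v$ with $v-\hat v=O(|y|^{\beta(1-k)})=O(|y|^{-\gamma})$. Its contact sets are compact, so it is smooth by (M1) and (M2).
\end{proof}

\subsection{The equation on a cylinder}
Use the coordinates $\tau=\log H(y)$ and $\omega$ on $\R^n\setminus\{0\}\cong\R\times\Sp$, and write
\[
v=w+H^\beta\psi(\tau,\omega).
\]
Divide \eqref{dual} by $|y|^a$. By Lemma~\ref{homogeneous}, it becomes
\begin{equation}\label{cylinder}
\cP\psi=N[\psi]+g,\qquad\cP=\Lambda(\beta+\partial_\tau)+\cL,\qquad g=(1+|y|^{-2})^{a/2}-1.
\end{equation}
Here $N[\psi]$ is a polynomial in the $2$-jet $j^2\psi$ without constant or linear terms, and its coefficients are smooth functions of $\omega$ alone. The function $g$ and its derivatives are $O(e^{-2\tau})$ as $\tau\to\infty$.

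Call $\nu$ a \emph{root} if $\Lambda(\beta+\nu)$ is an eigenvalue of $-\cL$. A \emph{mode} is a solution $e^{\nu\tau}\varphi$ of $\cP\psi=0$. Each eigenvalue gives two distinct real roots, one at least $-\beta$ and one at most $-m$. The modes with root $0$ form $Z_H$, and those with roots in $[-\beta,0)$ span $H^{-\beta}\cJ_H$.

Fix $p>n$, and put $W_\nu=e^{\nu\tau}W^{2,p}$ and $L_\nu=e^{\nu\tau}L^p$ on the whole cylinder. The theory of translation-invariant elliptic operators \cite[Section~1]{LM} gives the following.
\begin{enumerate}
\item[(L)] If $\nu$ is not a root, $\cP\colon W_\nu\to L_\nu$ is an isomorphism. If $\nu<\nu'$ are not roots and $e\in L_\nu\cap L_{\nu'}$, the two solutions of $\cP\psi=e$ differ by a finite sum of modes with roots in $(\nu,\nu')$.
\end{enumerate}
For such $\nu<\nu'$, let $W_{\nu,\nu'}$ and $L_{\nu,\nu'}$ be the spaces with weight $e^{\nu\tau}+e^{\nu'\tau}$. So $W_{\nu,\nu'}$ looks like $W_\nu$ for $\tau<0$ and like $W_{\nu'}$ for $\tau>0$. Splitting the right-hand side at $\tau=0$ and using (L), we obtain a bounded right inverse $\mathcal R_{\nu,\nu'}$ of $\cP\colon W_{\nu,\nu'}\to L_{\nu,\nu'}$. The kernel is spanned by the modes with roots in $(\nu,\nu')$.

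Choose $0<\delta<\min\{1,m-\beta\}$ so that the number $0$ and the nonzero roots in $[-\beta,1]$ are pairwise more than $2\delta$ apart. The \emph{admissible weights} are $\pm\delta$, $-\beta-\delta$, and $\nu-\delta/2$ for the roots $\nu\in[-\beta,0)$. They are finitely many, and none is a root.

Let $\chi(\tau)$ be smooth, equal to $0$ for $\tau\le0$ and to $1$ for $\tau\ge1$. Let $\tN=(1-\chi(\varepsilon^{-2}|j^2\psi|^2-1))N$. Then $\tN=N$ for $|j^2\psi|\le\varepsilon$, and the derivative of $\tN$ with respect to the jet is bounded by $C\min\{\varepsilon,|j^2\psi|\}$. We work with the two equations
\begin{align}
\cP\psi&=\tN[\psi],\label{autonomous}\\
\cP\psi&=\tN[\psi]+\chi g.\label{modified}
\end{align}
We fix $\varepsilon$ small enough for the next lemma, and for the two contractions in Steps~1 and~2 below.

\begin{lemma}\label{contraction}
\textup{(a)} Let $\nu$ be admissible, $\psi_0\in W^{2,p}_{\rm loc}$ and $e\in L_\nu$. The equation
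\[
\cP\eta=\tN[\psi_0+\eta]-\tN[\psi_0]+e
\]
has exactly one solution $\eta\in W_\nu$. In particular, two solutions of \eqref{autonomous}, or two solutions of \eqref{modified}, coincide if their difference lies in $W_\nu$.

\textup{(b)} A $W^{2,p}$ solution of either equation on $C_2=\{|\tau-\tau_0|<2\}$ is smooth there. On $C_1=\{|\tau-\tau_0|<1\}$ it satisfies
\[
\|\psi\|_{C^{2,1-n/p}(C_1)}\le C\|\psi\|_{W^{2,p}(C_2)}+C\|\chi g\|_{C^1(C_2)},
\]
where the last term is absent for \eqref{autonomous}. The difference $\eta$ of two solutions of the same equation satisfies $\|\eta\|_{W^{2,p}(C_1)}\le C\sup_{C_2}|\eta|$.
\end{lemma}

\begin{proof}
Part (a) follows from (L) and the contraction principle, since $\tN$ has Lipschitz constant $C\varepsilon$. In (b), the difference of two solutions solves a linear equation whose coefficients are within $C\varepsilon$ of those of $\cP$. For small $\varepsilon$ the interior $W^{2,p}$ estimate holds for such equations, which gives the last assertion. Difference quotients of $\psi$ in local coordinates solve equations of the same kind, with right-hand sides controlled in $L^p$ by $j^2\psi$ and $D(\chi g)$. So $\psi\in W^{3,p}$ locally, with an estimate. Sobolev embedding and Schauder theory finish the proof.
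\end{proof}

\subsection{The parametrization}

\begin{proof}[Proof of Theorem~\ref{classification}]
\step{Step 1. The vector field.}
The kernel of $\cP$ in $W_{-\delta,\delta}$ is $Z_H$. So $\cP$ has a bounded right inverse $\mathcal R_0$ there with $\Pi(\mathcal R_0e)(0,\cdot)=0$. For $z\in Z_H$, solve $\psi=z+\mathcal R_0\tN[\psi]$ by contraction. This gives the unique solution $\psi_z\in W_{-\delta,\delta}$ of \eqref{autonomous} with $\Pi\psi_z(0,\cdot)=z$. It depends on $z$ in a Lipschitz way, and it vanishes for $z=0$. Set
\[
X(z)=\Pi\,\partial_\tau\psi_z(0,\cdot),\qquad z(\tau)=\Pi\psi_z(\tau,\cdot).
\]
The field $X$ is Lipschitz, since $W^{2,p}\subset C^1$. By uniqueness, $\psi_z(\tau+\cdot,\cdot)=\psi_{z(\tau)}$, so $\dot z=X(z)$. By the Lipschitz bound and Lemma~\ref{contraction}(b), $z\in\cS_H$ if and only if $j^2\psi_z\to0$ as $\tau\to\infty$.

\step{Step 2. The solutions $v_{z,\xi}$.}
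The kernel of $\cP$ in $W_{-\beta-\delta,-\delta}$ is $H^{-\beta}\cJ_H$. For $z\in\cS_H$ and $\xi\in\cJ_H$, solve
\[
\eta=H^{-\beta}\xi+\mathcal R_{-\beta-\delta,-\delta}\bigl(\tN[\psi_z+\eta]-\tN[\psi_z]+\chi g\bigr)
\]
by contraction in this space, and put $\psi_{z,\xi}=\psi_z+\eta$. The map $\xi\mapsto\psi_{z,\xi}$ is a bijection from $\cJ_H$ onto the set of solutions of \eqref{modified} in $\psi_z+W_{-\beta-\delta,-\delta}$.

By Lemma~\ref{contraction}(b), $j^2\psi_{z,\xi}\to0$ as $\tau\to\infty$. So $\psi_{z,\xi}$ solves \eqref{cylinder} for large $\tau$. Lemma~\ref{gluing} gives a unique $v_{z,\xi}\in\cM_H$ with
\begin{equation}\label{tracking}
v_{z,\xi}=w+H^\beta\psi_{z,\xi}+O(|y|^{-\gamma}),
\end{equation}
where we fix $\gamma\in(\delta,m-\beta)$. For fixed $z$, the function $\eta$ is Lipschitz in $\xi$. Hence the barriers in Lemma~\ref{gluing}, and the error in \eqref{tracking}, are locally uniform in $\xi$. Compactness and uniqueness then give the continuity of $v_{z,\xi}$ in $\xi$.

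\step{Step 3. Injectivity.}
Suppose $v_{z,\xi}=v_{z',\xi'}$. By \eqref{tracking} and Lemma~\ref{contraction}(b), $\psi_{z,\xi}-\psi_{z',\xi'}$ has finite $W_{-\beta-\delta}$ norm on $\{\tau>0\}$. Hence $\psi_z-\psi_{z'}$ has finite $W_{-\delta}$ norm on $\{\tau>0\}$. The same is true on $\{\tau<0\}$ by the definition of $W_{-\delta,\delta}$. Lemma~\ref{contraction}(a) gives $z=z'$. Now $\psi_{z,\xi}-\psi_{z,\xi'}\in W_{-\beta-\delta}$ on the whole cylinder. So this difference vanishes, and $\xi=\xi'$.

\step{Step 4. Surjectivity.}
Let $v\in\cM_H$ and $\psi=H^{-\beta}(v-w)$. By Theorem~\ref{blowdown}, $\psi$ and all its derivatives tend to zero as $\tau\to\infty$. Therefore
\[
e=\tN[\chi\psi]+\chi g-\cP(\chi\psi)
\]
is smooth and compactly supported. Apply Lemma~\ref{contraction}(a) twice with $\psi_0=\chi\psi$: once with weight $-\beta-\delta$ and source $e$, and once with weight $-\delta$ and source $e-\chi g$. We obtain
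\[
\psi'\in\chi\psi+W_{-\beta-\delta}\ \text{ solving \eqref{modified}},\qquad
\psi''\in\chi\psi+W_{-\delta}\ \text{ solving \eqref{autonomous}}.
\]
Since $\psi''\in W_{-\delta,\delta}$ and $\psi''\to0$ as $\tau\to\infty$, we have $\psi''=\psi_z$ with $z\in\cS_H$. Since $\psi'-\psi''\in W_{-\beta-\delta,-\delta}$, we have $\psi'=\psi_{z,\xi}$ for some $\xi$. Finally $H^\beta(\psi-\psi')=O(|y|^{-\delta})$, so $v=v_{z,\xi}$ by the uniqueness in Lemma~\ref{gluing}.

\step{Step 5. Proof of \textup{(i)} and \textup{(iii)}.}
By \eqref{tracking}, $H^{-\beta}(v_{z,\xi}-w)=\psi_z+O(e^{-\delta\tau})$. This gives the formula in (i) and shows that $v_{0,\xi}$ is fast.

Conversely, let $v$ be fast, and keep the notation of Step~4. By interpolation, $j^2\psi=O(e^{-r\tau})$ for some $r\in(0,\delta]$. Then $\cP\psi=O(e^{-2r\tau})$ by \eqref{cylinder}. There is no root in $[-\delta,0)$, so (L) gives $\chi\psi\in W_{-r'}$ with $r'=\min\{\delta,3r/2\}$. By Lemma~\ref{contraction}(b), $j^2\psi=O(e^{-r'\tau})$. After finitely many steps we reach
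\begin{equation}\label{fastrate}
\chi\psi\in W_{-\delta},\qquad j^2\psi=O(e^{-\delta\tau}).
\end{equation}
So $\psi_z\in W_{-\delta}$, and $z=0$ by Lemma~\ref{contraction}(a). This proves (i). Part (iii) follows from (i) and Theorem~\ref{unique}.

\step{Step 6. Proof of \textup{(ii)}.}
Let $v_1\ne v_2$ be fast, and put $\eta=\chi H^{-\beta}(v_2-v_1)$. By \eqref{cylinder} and \eqref{fastrate}, $\eta\in W_{-\delta}$ and $|\cP\eta|\le Ce^{-\delta\tau}|j^2\eta|$ for large $\tau$. Suppose $\eta\in W_\nu$ with $\nu$ not a root, and choose $\nu'\in[\nu-\delta,\nu-\delta/2]$ which is not a root. By (L), $\eta$ is the sum of an element of $W_{\nu'}$ and of modes with roots in $(\nu',\nu)$. Start from $\nu=-\delta$, and repeat as long as no mode appears. If no mode with root at least $-\beta$ ever appeared, we would get $v_2-v_1\to0$, and so $v_1=v_2$ by comparison. The highest mode that appears gives the required $\phi$.

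For the converse, let $v_1=v_{0,\xi}$, and let $\phi\in\cJ_H$ be homogeneous of degree $\mu$. Put $\nu=\mu-\beta$, so that $\nu<-2\delta$, and let
\[
\psi_0=\psi_{0,\xi}+H^{-\beta}\phi,\qquad e=\tN[\psi_0]-\tN[\psi_{0,\xi}].
\]
Then $|e|\le Ce^{\nu\tau}\min\{1,e^{-\delta\tau}\}$, so $e\in L_{\nu-\delta/2}$. Lemma~\ref{contraction}(a) gives $\eta\in W_{\nu-\delta/2}$ such that $\psi_0+\eta$ solves \eqref{modified}. Its $2$-jet decays exponentially as $\tau\to\infty$. Lemma~\ref{gluing} turns it into a fast solution $v_2=v_1+\phi+o(|y|^\mu)$.
\end{proof}

\section{The round shrinker}\label{ball}

For part (i) of Theorem~\ref{round} we need a uniqueness statement for \eqref{shrinker}. Its proof uses a Kazdan--Warner identity of the type found by Chou--Wang~\cite{CW}.

\begin{proposition}\label{onlyball}
There is $a_0(n)>0$ such that every shrinker is constant when $0<a<a_0$.
\end{proposition}

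\begin{proof}
\step{Step 1. Isotropy.}
On the boundary of the body with support function $H$, the position is $DH(\omega)$ and the area element is $H^{-m-1}d\omega/b$. By the divergence theorem, $\int D(H^{-m})\otimes\omega\,d\omega$ is a multiple of $I$. Since $H^{-m}$ is homogeneous of degree $-m$, integration by parts on the sphere shows that this matrix equals $-\int H^{-m}(I+a\,\omega\otimes\omega)\,d\omega$. As $a\ne0$,
\begin{equation}\label{isotropy}
\int_{\Sp}H^{-m}\Bigl(\omega\otimes\omega-\frac In\Bigr)\,d\omega=0.
\end{equation}

\step{Step 2. Uniform bounds for $a\le1$.}
Let $V=\{H<1\}$ and $R=\sup_V|y|$. For a unit vector $e$, put $r=\sup_V|y\cdot e|$. In polar coordinates, \eqref{isotropy} says
\[
\int_V|y|^a(\omega\cdot e)^2\,dy=\frac1n\int_V|y|^a\,dy.
\]
For $0<\eta<1$, the set $V\cap B_{\eta R}$ lies in a slab of relative width $2\eta$, so its volume is at most $C\eta|V|$. On the rest of $V$ we have $|\omega\cdot e|\le r/(\eta R)$. By \eqref{doubling}, $1/n\le C\eta+r^2/(\eta R)^2$, and a small fixed $\eta$ gives $r\ge cR$. Lemma~\ref{sections}, applied to $w$ with $q=|y|^2$, shows that $-V\subset CV$ and $|V|^2R^a\approx1$. Hence $c\le H\le C$ on $\Sp$, uniformly for $a\le1$.

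\step{Step 3. Contradiction.}
Suppose $a_j\to0$ and $H_j$ are nonconstant shrinkers. A subsequence of the corresponding $w_j$ converges to an entire solution of $\det D^2w=1$ which is homogeneous of degree two. By the J\"orgens--Calabi--Pogorelov theorem, $2w=H^2=\sum l_iy_i^2$ in suitable orthonormal coordinates. If $l_1>l_2$, exchanging $\omega_1$ and $\omega_2$ shows that $\int H^{-n}(\omega_1^2-\omega_2^2)<0$, contrary to the limit of \eqref{isotropy}. So $H\equiv1$, and $H_j\to1$ smoothly by (M2).

Write $H_j=r_j(1+\varphi_j)$, where $r_j$ is the constant shrinker. Then $\varphi_j\to0$ smoothly, and \eqref{shrinker} gives
\[
\|\Delta\varphi_j+(2n+a_j)\varphi_j\|_{C^{1/2}}\le C\|\varphi_j\|_{C^{2,1/2}}^2.
\]
By Schauder estimates, a subsequence of $\varphi_j/\sup|\varphi_j|$ converges to a nonzero solution $\varphi$ of $\Delta\varphi+2n\varphi=0$. This is a spherical harmonic of degree two. But \eqref{isotropy} gives $\int\varphi\,(\omega\otimes\omega-I/n)=0$, so $\varphi=0$, a contradiction.
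\end{proof}

\begin{proof}[Proof of Theorem~\ref{round}]
\step{Step 1. Proof of \textup{(i)}.}
Let $0<a<\min\{a_0,n+3\}$. The only shrinker is round, and $2n<n+m<3(n+1)$. So $Z_H=\{0\}$, and every translator is fast. The homogeneous elements of $\cJ_H$ are the constants, the linear functions and the functions $|y|^{\mu-2}y\cdot\Xi y$, where $\mu>1$. By Theorem~\ref{classification}(ii), every $v$ has the stated expansion and every $\Xi$ occurs. Suppose two solutions have the same $\Xi$. Their difference is zero or has an affine leading term. Subtract that term from one of them, and repeat once. We find that they differ by an affine function.

\step{Step 2. Expansion of $X$.}
Let $N_2$ be the quadratic part of $N$. By Lemma~\ref{contraction}(b), $|j^2\psi_z|\le C|z|e^{\delta|\tau|}$. As $z\to0$, the functions $\psi_z/|z|$ are locally precompact in $C^2$, and each limit lies in $W_{-\delta,\delta}$ and solves $\cP\psi=0$. Therefore
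\begin{equation}\label{tangent}
\psi_z=z+o(|z|)\qquad\text{locally in }C^2.
\end{equation}
Projecting \eqref{autonomous} onto $Z_H$ gives $\ddot z+k\dot z=b\,\Pi\tN[\psi_z]$, where $k=b\Lambda'(\beta)>2>2\delta$. By dominated convergence,
\[
X(z)=b\int_{-\infty}^0e^{k\tau}\,\Pi\tN[\psi_z]\,d\tau=\frac bk\,\Pi N_2[z]+o(|z|^2).
\]

\step{Step 3. The quadratic term.}
Now let $H$ be round and $-\Delta\varphi=\lambda\varphi$, where $\lambda=n+m$. For small $\zeta\in\R$, write $w+\zeta H^\beta\varphi=\beta^{-1}H^\beta(1+\tilde\varphi)^\beta$, so that $\tilde\varphi=\zeta\varphi+O(\zeta^2)$. By \eqref{detw},
\[
1-N[\zeta\varphi]=(1+\tilde\varphi)^{m+1}\det(I+A[\tilde\varphi]).
\]
The part of the right side that is linear in $\tilde\varphi$ is $(\Delta+\lambda)\tilde\varphi$, which is orthogonal to $\varphi$. Let $e_2$ denote the second elementary symmetric function of the eigenvalues. Using $\tr A[\varphi]=-(m+1)\varphi$, we get
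\[
-\int\varphi\,N_2[\varphi]=\int\varphi\,e_2(A[\varphi])-\frac{(m+1)(m+2)}2\int\varphi^3.
\]
Integration by parts and Bochner's formula give
\[
\int\varphi|\nabla\varphi|^2=\frac\lambda2\int\varphi^3,\qquad
\int\varphi|\nabla^2\varphi|^2=\frac\lambda2\Bigl(\frac\lambda2-n+2\Bigr)\int\varphi^3.
\]
Consequently
\[
\int\varphi\,e_2(A[\varphi])=\Bigl(\frac{3\lambda^2}8-\frac{3(n-2)\lambda}4+\frac{(n-1)(n-2)}2\Bigr)\int\varphi^3.
\]
Substituting $m=\lambda-n$, we arrive at
\begin{equation}\label{cubic}
\int\varphi\,N_2[\varphi]=\frac{\lambda(\lambda-2n)}8\int\varphi^3.
\end{equation}

\step{Step 4. Proof of \textup{(ii)}.}
Here $\lambda>2n$. For $n\ge3$, a zonal harmonic of even degree has $\int\varphi^3\ne0$, by Dougall's formula for products of ultraspherical polynomials \cite[Section~6.8]{AAR}. So \eqref{cubic} is nonzero. Equation \eqref{autonomous} is invariant under $O(n)$, so $X$ is equivariant by the uniqueness of $\psi_z$. The line $\R\varphi$ is the fixed set of $O(n-1)$ in $Z_H$, and is therefore invariant under $X$. On it, writing $z=\zeta\varphi$, we have $\dot\zeta=(c_1+o(1))\zeta^2$ as $\zeta\to0$, with $c_1\ne0$.

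Take $\zeta(0)$ small with $c_1\zeta(0)<0$. Then $z\in\cS_H$ and $\tau\zeta(\tau)\to-1/c_1$. By \eqref{tangent}, $\psi_z(\tau,\cdot)=\psi_{z(\tau)}(0,\cdot)=\zeta(\tau)(\varphi+o(1))$. Since $H^{-\beta}(v_{z,0}-w)=\psi_z+O(e^{-\delta\tau})$, the solution $v_{z,0}$ has the required expansion.
\end{proof}

\appendix
\section{A \L ojasiewicz inequality}\label{appendix}

Since $\cG$ is fully nonlinear, we check that the reduction of Simon~\cite{S} applies to it; compare \cite{A97}. Here $\|\cdot\|$ is the norm of $L^2(\Sp)$.

\begin{lemma}\label{lojasiewicz}
For each shrinker $H$ there are $\theta\in(0,\frac12]$ and $C$ such that
\[
|J(s)-J(H)|^{1-\theta}\le C\|\cG(s)\|
\]
for all $s$ near $H$ in $C^{2,1/2}(\Sp)$. If $H$ is integrable, one can take $\theta=\frac12$.
\end{lemma}

\begin{proof}
The maps $J$ and $\cG\colon C^{2,1/2}\to C^{1/2}$ are analytic near $H$, and
\[
\cG'(H)(H\varphi)=\det A[H]\,(\cL+n+m)\varphi.
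\]
So $\cG'(H)$ is elliptic and self-adjoint, with kernel $Y=HZ_H$. Let $\pi$ be the $L^2$ projection onto $Y$, and put $\mathcal N(s)=\cG(s)+\pi(s-H)$. The operator $\mathcal N'(H)$ is invertible from $C^{2,1/2}$ to $C^{1/2}$ and from $W^{2,2}$ to $L^2$. Hence $\mathcal N$ has an analytic local inverse. The coefficients of $\cG'(s)$ are uniformly close to those of $\cG'(H)$, so for $s_1,s_2$ near $H$,
\[
\|\cG(s_1)-\cG(s_2)\|\le C\|s_1-s_2\|_{W^{2,2}}\le C\|\mathcal N(s_1)-\mathcal N(s_2)\|.
\]

Given $s$, put $\zeta=\pi(s-H)$ and $\bar s=\mathcal N^{-1}(\zeta)$. Then $\mathcal N(s)-\mathcal N(\bar s)=\cG(s)$. It follows that $\|s-\bar s\|_{W^{2,2}}\le C\|\cG(s)\|$, and that $\|\cG\|\le C\|\cG(s)\|$ on the segment from $s$ to $\bar s$. Therefore
\[
|J(s)-J(\bar s)|\le C\|\cG(s)\|^2.
\]
The function $J_0=J\circ\mathcal N^{-1}$ is analytic on the finite-dimensional space $Y$, and $|\nabla J_0(\zeta)|\le C\|\cG(\bar s)\|\le C\|\cG(s)\|$. The classical \L ojasiewicz inequality $|J_0(\zeta)-J_0(0)|^{1-\theta}\le C|\nabla J_0(\zeta)|$ gives the first assertion.

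A shrinker $s$ near $H$ equals $\mathcal N^{-1}(\pi(s-H))$, so $s\mapsto\pi(s-H)$ is injective on such shrinkers. If $H$ is integrable, invariance of domain shows that $\mathcal N^{-1}(\zeta)$ is a shrinker for all small $\zeta\in Y$. Then $J_0$ is constant near $0$, and $\theta=\frac12$ is allowed.
\end{proof}

\end{document}
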